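\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\renewcommand\ge{\geqslant}
\renewcommand\le{\leqslant}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\e{\varepsilon}
\def\l{\lambda}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\diam{\operatorname{diam}}
\def\MM{{\mathfrak M}}
\def\DD{{\mathscr D}}
\def\PP{{\mathscr P}}
\def\CC{{\mathscr C}}
\def\wX{\widetilde X}

\begin{document}

\title[Zeros of pseudoabelian integrals]
{A computable bound for the number of zeros of pseudoabelian integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the number of zeros of the integral of a rational 1-form over
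the ovals of a Darbouxian first integral $\prod p_j^{\l_j}$ by a
computable function of the degrees and of one small divisor of the
exponents. Nothing is assumed about the curves $\{p_j=0\}$. For the order
of vanishing at a center the bound depends on the degrees alone, so the
tangential center problem for Darbouxian systems is algorithmically
solvable.
\end{abstract}

\maketitle

\section{Effective bounds for perturbations of integrable systems}

\subsection{Pseudoabelian integrals}
Let $p_1,\dots,p_n\in\R[x,y]$ be nonzero polynomials, and let
$\l_1,\dots,\l_n$ be nonzero real numbers. Put
\begin{equation}\label{eq:data}
 \theta=\sum_{j=1}^n\l_j\frac{dp_j}{p_j},\qquad
 f=\prod_{j=1}^n|p_j|^{\l_j},\qquad
 \omega=\frac{\omega_0}{(p_1\cdots p_n)^e},
\end{equation}
where $\omega_0$ is a real polynomial 1-form and $e\ge0$ is an integer.
The equation $\theta=0$ defines a \emph{Darbouxian} foliation with first
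integral $f$. An \emph{oval} is a compact nonsingular component of a level
curve of $f$ in $\{p_1\cdots p_n\ne0\}$. A continuous family of ovals
$L_t\subseteq\{f=t\}$ gives the \emph{pseudoabelian integral}
\begin{equation}\label{eq:I}
 I(t)=\oint_{L_t}\omega,\qquad t\in(\alpha,\beta).
\end{equation}
We say that $I$ has \emph{degree at most $d$} if $n$, $e$, $\deg\omega_0$
and all $\deg p_j$ are at most $d$.

If $I\not\equiv0$, its zeros, counted with multiplicities, bound the
number of limit cycles of $\theta+\e\omega=0$ that tend to ovals of the
family as $\e\to0$. To estimate this number is the Darbouxian case of the
infinitesimal Hilbert problem \cite{Ar}. Novikov \cite{N} conjectured that
it is bounded in terms of the degree, and raised the further question
whether a bound can be computed. This paper is about the second question.

\subsection{Known bounds: Hamiltonian and Darbouxian cases}

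\subsubsection{Abelian integrals}
For Hamiltonian foliations a uniform bound exists by the theorem of
Varchenko and Khovanskii \cite{V,Kh}. Binyamini, Novikov and Yakovenko
\cite{BNY} found an explicit one; see also \cite{BD}. The explicit bounds
rest on the Picard--Fuchs equation.

\subsubsection{The Darbouxian case}
For irrational exponents no such equation is available. Novikov \cite{N}
and Bobie\'nski and Marde\v si\'c \cite{BM} proved that the number of
zeros near $t=0$ is locally bounded, provided that the curves $\{p_j=0\}$
are smooth and meet transversally. Particular degenerations were treated
in \cite{BMN1,BMN2}. The recent manuscript \cite{O} gives a uniform bound
for the number of limit cycles of a polynomial vector field of given
degree, and hence for the number of sign changes of $I$. All these bounds
are existential. We know of no earlier computable bound, even for one
fixed irrational vector of exponents, and we do not use these results.

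\subsection{Principal result}
For $k\in\Z^n$ let $\|k\|=\max|k_j|$.

\begin{Def}
The \emph{small divisor of order $K$} of $\l=(\l_1,\dots,\l_n)$ is
\[
 \delta_K(\l)=\frac{\min\{|k\cdot\l| :\ k\in\Z^n,\ \|k\|\le K,\
 k\cdot\l\ne0\}}{\max_j|\l_j|}.
\]
\end{Def}

Zeros are always counted with multiplicities. If at an end of
$(\alpha,\beta)$ the ovals shrink to a \emph{center}, by which we mean a
nondegenerate extremum of $\log f$, then $I$ is analytic at that end and
we include its order there in the count.

\begin{Thm}[computable non-oscillation]\label{thm:main}
There are computable functions $K(d)$ and $\Psi(d,\delta)$, where
$\delta>0$ is rational, with the following property. A pseudoabelian
integral of degree at most $d$ whose exponents satisfy
$\delta_{K(d)}(\l)\ge\delta$ either vanishes identically or has at most
$\Psi(d,\delta)$ zeros.
\end{Thm}

Since $\delta_K(\l)>0$ for every $\l$, the theorem applies to every
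foliation \eqref{eq:data}. The condition on $\l$ involves only finitely
many linear forms, and exact resonances are allowed. For given $d$ and
$\delta$ it excludes a set of exponents of relative measure $O(\delta)$.
The zeros are counted on the whole interval $(\alpha,\beta)$. The bound is
uniform over \emph{all} polynomials $p_j$, so the curves may be singular,
tangent, reducible or coincident.

At a center the small divisor can be eliminated.

\begin{Thm}[tangential center problem]\label{thm:center}
There is a computable function $\nu(d)$ such that a pseudoabelian integral
of degree at most $d$ which vanishes at a center to order greater than
$\nu(d)$ vanishes identically.
\end{Thm}

Thus in each degree one can compute a finite list of algebraic conditions
on $(\theta,\omega)$ that is equivalent to $I\equiv0$ near the center.

Theorem~\ref{thm:main} falls short of a complete answer to Novikov's
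question. We have not removed $\delta$ from the global bound, and forms
$\theta$ with multiple poles or non-real residues are not covered. Also,
$\Psi$ is given by an algorithm, and we do not estimate its growth.

\subsection{Proofs: difference equations and Noetherian modules}
We work in the variable $u=\log t$. The place of the Picard--Fuchs
equation is taken by two topological facts. In a small disc the branches
of $I$ span a space of bounded dimension. In a vertical strip free of
critical values they lie in a finitely generated module over a ring of
translations, and they satisfy a difference equation. For $\Re u\ll0$ such
an equation appears in \cite{N,BM}.

When the curves degenerate, the $u$-plane splits into finitely many thick
parts joined by long necks. If a branch has very many zeros in a thick
part, then one of its continuations grows very fast along some neck. It
reaches another thick part with a much greater size and with the same
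defect. Repeating this produces a strictly increasing chain of submodules,
which is impossible. In the necks we count zeros by a Mellin transform.

The argument is carried out in an arbitrary nonstandard model of set
theory. This shows that some bound is \emph{provable}, so it can be found
by enumerating proofs. This device goes back to A.~Robinson; compare
\cite{DS}.

Several other ideas are borrowed. Control of growth by monodromy is due to
Ilyashenko and Yakovenko \cite{IY}. The chain homotopy in
Lemma~\ref{lem:strip} follows Bieri and Renz \cite{BR}.
Lemma~\ref{lem:spectrum} is a variant of Borel's proof of the monodromy
theorem \cite{S}. Lemma~\ref{lem:mellin} combines Leont'ev's interpolating
function \cite{L} with the contour used in \cite{N}.

\section{Reduction to a nonstandard statement}

\subsection{Removing short resonances}\label{ssec:res}
Put $m=d(d+1)$. For each $n\le d$ and each rational subspace
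$E\subsetneq\R^n$ choose, by a fixed algorithm, an integer $r\times n$
matrix $G=G_E$ that maps $\Z^n$ onto $\Z^r$ with kernel $E\cap\Z^n$. Let
\[
 k_G=2m^2\max|G_{lj}|.
\]
Put $K_0=1$. Given $K_i$, compute $K_{i+1}\ge K_i$ with the following
property: if $E$ is spanned by integer vectors of norm at most $K_i$, then
every $k\in\Z^r$ with $\|k\|\le k_G$ has a $G$-preimage of norm at most
$K_{i+1}$. We set $K(d)=K_d$.

Let $\max|\l_j|=1$ and $\delta_{K(d)}(\l)\ge\delta$. Let $E_i$ be spanned
by the $k$ with $\|k\|\le K_i$ and $k\cdot\l=0$. Since $\dim E_i<d$, we
have $E_i=E_{i+1}$ for some $i<d$. With $G=G_{E_i}$ we can write
$\l=G^{\mathsf T}\kappa$ and
\[
 \theta=\theta_\kappa=\sum_{l=1}^r\kappa_l\,\frac{dg_l}{g_l},
 \qquad g_l=\prod_jp_j^{G_{lj}}.
\]
By the choice of $K_{i+1}$ we have $|k\cdot\kappa|\ge\delta$ for
$0<\|k\|\le k_G$.

\begin{Def}
The pair $(p,\kappa)$ is \emph{regular} if the following hold.
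\begin{enumerate}
\item Each $p_j$ has degree $d$ or $d+1$. The complex curves $\{p_j=0\}$
are smooth, and together with the line at infinity they form a normal
crossing divisor $\DD\subset\C P^2$.
\item $\max|\l_j|\le2$, all residues of $\theta_\kappa$ along $\DD$ have
modulus at least $\delta/2$, and $|k\cdot\kappa|\ge\delta/2$ for
$0<\|k\|\le k_G$.
\end{enumerate}
\end{Def}

For a regular pair let $X=\C P^2\setminus\DD$. As a section of
$\Omega^1(\log\DD)$, the form $\theta_\kappa$ has no zeros on $\DD$. Its
zeros, the \emph{critical points}, form a compact analytic subset of the
affine variety $X$. They are therefore isolated, and there are at most
$m^2$ of them. From now on we regard $I$ as a function of $u=\log t$.

\begin{Lem}\label{lem:generic}
Suppose that a nonzero integral as in Theorem~\ref{thm:main} has at least
$N$ zeros. Then there are a regular pair with rational $\kappa$ and
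nondegenerate critical points, and a nonzero integral $I$ for this pair
with the same $\omega_0$ and $e$, with the following properties. The
function $I$ is holomorphic near a rectangle
$\Omega=[u_1,u_2]+i[-\e,\e]$, $\e<1$, and has at least $N$ zeros in
$\Omega$. Each point of $\Omega$ is within distance $1$ of a point of
$\Omega$ where $I$ is the integral over a real oval.
\end{Lem}

\begin{proof}
We may assume that all $p_j$ are positive on the ovals. Choose a compact
segment carrying $N$ zeros and a thin rectangle $\Omega$ around it. On
$\Omega$ the integral depends continuously on $(p,\kappa)$; near a center
this follows from the Morse lemma with parameters. So the zeros survive
small perturbations.

Make $\kappa$ rational. Replace the $p_j$ by nearby generic polynomials of
degree $d$, but give $p_1$ degree $d+1$ if originally $\sum\l_j=0$. Then
the residue at infinity also has modulus at least $\delta/2$. The critical
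points are nondegenerate by Sard's theorem, since the 1-jet of $p_1$ at
any point can be varied freely.
\end{proof}

\subsection{Almost critical points}
The next lemma is the reason for the condition on the small divisor. Its
point is uniformity in the curves.

\begin{Lem}\label{lem:almost}
For each $\e\in(0,\frac12)$ there is $\tau>0$, depending only on
$d,\delta,G,\e$, with the following property. Let $(p,\kappa)$ be regular
and let $\xi\in\C^r$, $|\xi|\le\tau$. Then every zero $z$ of
$\theta_{\kappa+\xi}$ lies in $X$, and there is a zero $z'$ of
$\theta_\kappa$ such that $|g_l(z)/g_l(z')-1|<\e$ for all $l$.
\end{Lem}

\begin{proof}
For small $\tau$ and $|s|<2$ the residues of $\theta_{\kappa+s\xi}$ are
nonzero. Hence the set $\{(z,s):\theta_{\kappa+s\xi}(z)=0\}$ is proper
over the $s$-disc and has finite fibers, all contained in $X$. It is given
by two equations in three variables, so it is a branched covering. Lifting
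$[0,1]$ gives an arc $z(s)$ from a zero $z'$ of $\theta_\kappa$ to $z$.
Along it
\begin{equation}\label{eq:arc}
 |\kappa\cdot d\log g|\le\tau\,|d\log g|.
\end{equation}

If $\theta_\kappa\wedge\theta_\xi\equiv0$, then $\theta_\xi/\theta_\kappa$
is holomorphic outside a finite subset of $\C P^2$. It is then constant,
and we can take $z'=z$. Otherwise the arc lies on the curve
$\{\theta_\kappa\wedge\theta_\xi=0\}$, of degree at most $2m$. The image
of this curve under $(g_l/g_l(z'))_l$ has degree at most $k_G$ over each
factor of $(\C P^1)^r$.

Suppose that the lemma fails for a sequence of data with $\tau\to0$. Stop
the image of each arc when it leaves the polydisc of radius $\e$ about
$(1,\dots,1)$. These arcs lie on semialgebraic curves of bounded
complexity, so their lengths are bounded. Pass to a subsequence along which
$\kappa$, the image curves and the stopped arcs converge. By
\eqref{eq:arc} we obtain an algebraic curve, with the same degree bounds,
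that contains a nontrivial continuum on which
$\sum\kappa_l\log\zeta_l=0$. Here $\zeta_l$ are the coordinates.

Thus $\sum\kappa_l\,d\zeta_l/\zeta_l$ vanishes on an irreducible
component. Some $\zeta_l$ has a zero on the normalization of this
component. The residue at that point gives $k\cdot\kappa=0$ with
$0<\|k\|\le k_G$, a contradiction.
\end{proof}

\subsection{The model}\label{ssec:model}
Fix a sound, recursively axiomatized theory $\mathsf T$ in which ordinary
mathematics can be carried out. Zermelo set theory with choice will do.
Let $\MM$ be any $\aleph_1$-saturated model of $\mathsf T$. Objects of
$\MM$ are called \emph{internal}, and the classical theorems apply to
them.

The symbols $\Z$ and $\Q$ keep their ordinary meaning, and so do the words
``finitely many'', ``finite set'' and ``finite dimension''. A number of
$\MM$ is \emph{finite} if its modulus is bounded by an ordinary integer.
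It is \emph{appreciable} if it is finite and not infinitesimal. An internal
set of finite real numbers has a finite supremum. The letter $C$ denotes
finite constants.

We do not assume that $\MM$ is an elementary extension of the ordinary
universe, so there is no general transfer principle. We use two
substitutes.

First, the reals of $\MM$ form a real closed field. For rational
$\delta,\e,\tau$, Lemma~\ref{lem:almost} is a sentence in the language of
ordered fields. By Tarski's theorem it holds in $\MM$ with an ordinary
rational $\tau$.

Second, Berarducci and Servi \cite{BS} give an algorithm that bounds the
number of connected components of any set definable in
$(\R,+,\cdot,\exp,\arctan)$. The bound is computed from the defining
formula and is uniform in the parameters. An ordinary formula produces an
ordinary bound, so the corresponding structure in $\MM$ is o-minimal. The
word \emph{definable} will refer to this structure, with parameters. The
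triangulation and trivialization theorems \cite[Chapters 8, 9]{D} hold in
it, with finitely many simplices and strata.

A \emph{definable cycle} is a 1-cycle that is a $\Q$-linear combination of
finitely many definable paths.

\begin{Lem}\label{lem:def}
Let $A\subseteq W$ be definable sets. The classes of definable cycles in
$W$ form a $\Q$-space of finite dimension. If a definable cycle is
homologous in $W$ to an internal cycle in $A$, then it is homologous in
$W$ to a definable cycle in $A$.
\end{Lem}

\begin{proof}
Triangulate $W$ compatibly with $A$ and with the cycles in question. The
first claim follows. The second says that a finite linear system over $\Q$
that is solvable in $\MM$ is solvable in $\Q$.
\end{proof}

Theorem~\ref{thm:main} will be deduced in Section~\ref{ssec:proof} from
the following statement.

\begin{Prop}\label{prop:finite}
Let $d,\delta,G$ be ordinary, and let $I$ and $\Omega$ be internal objects
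as in the conclusion of Lemma~\ref{lem:generic}. Then $I$ has finitely
many zeros in $\Omega$.
\end{Prop}

Until Section~\ref{ssec:proof} we work in $\MM$ with these data. The
common denominator $q$ of the $\kappa_l$ may be infinite, and the curves
may be infinitely close to any degenerate configuration.

\section{Analytic continuation of periods}

\subsection{Tame germs}
Put
\[
 \wX=\{(z,w)\in X\times\C^r:\ e^{w_l}=g_l(z)\},\qquad
 U=\kappa\cdot w,\qquad F_u=U^{-1}(u).
\]
Then $dU=\theta$. The deck transformation $T^k$ adds $2\pi ik$ to $w$. For
finite $K$ the set $\wX_K=\{|\Im w|<K\}$ is definable, and a definable
cycle in $\wX$ means one in some $\wX_K$. Definable paths in $X$ have such
lifts, because $\Im g_l$ changes sign finitely many times along them.

The critical values of $U$ form a discrete set, since $\kappa$ is
rational. Let $\CC$ be the set of values of $U$ at the critical points with
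finite $\Im w$. It is countable and invariant under translation by
$2\pi i\,\kappa\cdot k$, $k\in\Z^r$. For $(z,w)\in\wX$ let $\varrho$ be
the distance from $w$ to the set of $w$-coordinates of all critical points.
This number depends only on $z$.

\begin{Lem}\label{lem:field}
For each appreciable $\e>0$ there is a smooth section $v$ of the
logarithmic tangent bundle of $(\C P^2,\DD)$, defined outside the critical
points, such that $\theta(v)=1$ everywhere and $|dw(v)|\le C$ on
$\{\varrho\ge\e\}$.
\end{Lem}

\begin{proof}
By Lemma~\ref{lem:almost} there is an ordinary $\tau>0$ such that no form
$\theta_{\kappa+\xi}$ with $|\xi|\le\tau$ vanishes on the closed set
$\DD\cup\{\varrho\ge\e\}$. At each point of this set there is a vector
with $\theta(v)=1$ and $|dw(v)|<1/\tau$. Indeed, otherwise
$|\theta|\le\tau|dw|$ at that point, and the Hahn--Banach theorem gives
$\theta=-\xi\cdot dw$ there with $|\xi|\le\tau$. The conditions on $v$ are
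convex, so a partition of unity completes the proof.
\end{proof}

Trajectories of complex multiples of $v$ do not reach $\DD$. Hence $U$ is
a locally trivial fibration over the noncritical values, and a cycle in
$F_u$ defines a holomorphic germ $\oint\omega$, its \emph{period}.

\begin{Def}
A germ at a noncritical value $u$ is \emph{tame} if it is the period of a
definable cycle in $F_u$. A holomorphic germ at a critical value is tame
if it is tame at all nearby points.
\end{Def}

The integral over a real oval is tame. A \emph{polygonal path} will always
consist of finitely many segments.

\subsection{Continuation in a disc}

\begin{Lem}\label{lem:disc}
There is an appreciable $\eta>0$ with the following property. Let $h$ be a
tame germ at a point of a disc $\Delta$ of radius $\eta$. Then there is a
finite set $S\subset\CC$ such that $h$ continues along every path in
$\Delta\setminus S$ as the period of a cycle depending continuously on the
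path. The continuations along polygonal paths are tame. Those along
polygonal loops span a $\Q$-space $V$ of finite dimension.
\end{Lem}

\begin{proof}
Take $\e=1/(20m^2)$. There are at most $m^2$ critical points in $X$, so on
each component of $\{\varrho<5\e\}\subset\wX$ the vector $w$ varies by at
most $1/2$. Take $v$ and $C$ from Lemma~\ref{lem:field}, and put
$\eta=\e/C$.

Let $u_0$ be the center of $\Delta$. The time-one flows of $(u-u_0)v$
define an open embedding over $\Delta$,
\[
 \Phi:\bigl(F_{u_0}\cap\{\varrho>2\e\}\bigr)\times\Delta\to
 U^{-1}(\Delta),
\]
which changes $w$ by at most $\e$. Let $O$ be the image of
$(F_{u_0}\cap\{\varrho\ge4\e\})\times\Delta$. Flowing backwards shows that
the complement of $O$ lies in $\{\varrho<5\e\}$.

The product structure $\Phi$ gives a flat connection on its image. Glue it
to the connection defined by $v$, using a cutoff function on $F_{u_0}$
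that equals $1$ for $\varrho\ge4\e$ and $0$ for $\varrho\le3\e$. Away from
the critical points, $v$ and its derivatives are bounded in logarithmic
coordinates by some internal constant. So horizontal lifts for the new
connection exist as long as they avoid the critical points.

A lift that starts in $O$ stays in one leaf $\Phi(\{z\}\times\Delta)$. Any
other lift stays in one component of $\{\varrho<5\e\}$. In both cases $w$
changes by at most $1/2$, \emph{however long the path in $\Delta$ is}.

Let $h$ be the period of a definable cycle in $\wX_K$, and let $S$ be the
set of values in $\Delta$ of the critical points in $\wX_{K+1}$. The cycle
can be transported along all paths in $\Delta\setminus S$, and it stays in
$\wX_{K+1}$. For a polygonal path $\gamma$ that avoids all critical values,
apply Lemma~\ref{lem:def} to
\[
 W=\{(x,s)\in\wX_{K+1}\times[0,1]:\ U(x)=\gamma(s)\},\qquad A=W\cap\{s=1\}.
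\]
It shows that the continuation is the period of a definable cycle in
$F_{\gamma(1)}\cap\wX_{K+1}$. The classes of such cycles form a space of
finite dimension. Other polygonal paths are handled by a small
perturbation.
\end{proof}

In particular, tameness is preserved by continuation along polygonal paths
of finite length. By a \emph{branch of $V$} we mean a continuation of an
element of $V$ along a polygonal path in $\Delta\setminus S$.

\subsection{Continuation in a vertical strip}
The function $\Re U$ is single-valued and definable on $X$. Choose a
nonempty finite set of real numbers that contains the real parts of all
critical values, and such that $\Re U$ is definably trivial over each
complementary interval $J$. We call these numbers, and the vertical lines
through them, \emph{walls}. Let $R=\Q[\Z^r]$. This Noetherian ring acts on
functions in a vertical strip by $T^kh(u)=h(u-2\pi i\,\kappa\cdot k)$.

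\begin{Lem}\label{lem:strip}
Suppose that the length of $J$ is not infinitesimal. Then there is a
finitely generated $R$-module $\PP_J$ of functions holomorphic in
$\{\Re u\in J\}$ with the following properties.
\begin{enumerate}
\item At a point of the strip with finite $\Im u$ that is not infinitely
close to a wall, the tame germs are exactly the germs of elements of
$\PP_J$.
\item All $h\in\PP_J$ satisfy a common equation
\begin{equation}\label{eq:diff}
 \sum_{j=0}^l a_j\,h(u+iy_j)=0,\qquad a_j\in\Q,\quad a_0a_l\ne0,
\end{equation}
in which $l$ is finite, $y_0=0$, $y_l=H\ge1$ is finite, and
$1\le y_j\le H-1$ for $0<j<l$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $\PP_J$ consist of the periods of definable cycles in
$\{\Re U\in J\}\subset\wX$, a set that is a product over the strip. Fix
$a\in J$ not infinitely close to a wall. The set $\{\Re U\in J\}\subset X$
has a definable deformation retraction onto $Y=\{\Re U=a\}$, and $Y$ has
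one onto a finite simplicial complex. Lift its simplices to $\wX$ and take
their $\Z^r$-translates. We get a complex $C_*$ of free $R$-modules of
finite rank, and $\PP_J$ is a quotient of $H_1(C_*)$.

On $Y$ the function $\varrho$ has an appreciable lower bound. So by
Lemma~\ref{lem:field} we may assume that $|dw(v)|\le C$ on $Y$. The field
$iv$ is tangent to $Y$ and increases $\Im U$ with unit speed. It pushes a
definable cycle over $Y$ into $F_{a+iy}$, for finite $y$, within some
$\wX_K$. Together with Lemma~\ref{lem:def} this proves (1).

Now apply the flow of $iv$ for a sufficiently large finite time, then the
retraction, then cellular approximation. This gives a chain map $A$ and a
chain homotopy $B$ with
\[
 1-A=\partial B+B\partial .
\]
The matrices $A$ and $B$ involve finitely many monomials $T^k$, and those
in $A$ satisfy $2\pi\kappa\cdot k\ge1$. The identity is a finite linear
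system for the coefficients, so we can take them in $\Q$.

Put $P_+=\det(1-A|C_1)$. By the Cayley--Hamilton theorem, $P_+$ is the
product of $1-A$ and a polynomial in $A$, so it annihilates $H_1(C_*)$. It
equals $1$ plus terms with $2\pi\kappa\cdot k\ge1$. The reverse flow gives
an annihilator $P_-$, equal to $1$ plus terms with
$2\pi\kappa\cdot k\le-1$. If $\kappa\cdot k$ is large enough, then
$P_++T^kP_-$ yields \eqref{eq:diff}.
\end{proof}

\begin{Lem}\label{lem:growth}
Each branch of $V$ is bounded in sectors at each point of $S$. If $J$ is
unbounded and $h\in\PP_J$, then $|h(u)|\le Ae^{b|\Re u|}$ as
$\Re u\to\pm\infty$ with $\Im u$ bounded. Here $b$ is finite, while $A$
may be infinite.
\end{Lem}

\begin{proof}
The first claim is classical. Near the value $c$ of nondegenerate critical
points, a period has the form $h_1+h_2\cdot(u-c)\log(u-c)$ with $h_1,h_2$
holomorphic.

For the second claim, note that $e^{qU}$ is a rational function on $X$. So
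$h$ is an Abelian integral in the variable $e^{qu}$. It has a convergent
expansion in real powers and logarithms of this variable, and it is enough
to estimate it for real $u$.

At each point of $\DD$ choose the logarithmic vector $v=x\partial_x/\ell$,
where $x=0$ is a component of $\DD$ through the point and $\ell$ is its
residue. Extend these vectors locally and glue them. Since
$|\ell|\ge\delta/2$, we obtain a field near $\DD$ with $\theta(v)=1$ along
which all $\log|p_j|$ and $\log(1+|z|^2)$ change at a finite rate. For
large $|u|$, transport along this field keeps the cycle in the set
\[
 \bigl\{z\in X:\ e^{qU}=e^{qu},\quad
 |z|\le A_0e^{b_0|u|},\quad |p_j(z)|^{-1}\le A_0e^{b_0|u|}\bigr\},
\]
where $b_0$ is a finite integer.

In $\MM$ these sets form a semialgebraic family in $e^{qu}$. By Hardt's
theorem, for large $|u|$ the cycles can be replaced by a homologous
semialgebraic family of cycles in the same sets. By the Cauchy--Crofton
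formula their lengths are at most $A_1e^{b_0|u|}$. The estimate follows.
\end{proof}

\section{Necks and their Mellin transforms}

\subsection{Clusters and necks}
Let $\Delta,S,V$ be as in Lemma~\ref{lem:disc}. A \emph{cluster} is either
a single point of $S$ or a set
\[
 \{c'\in S:\ (c'-c)/(c''-c)\text{ is finite}\},
\]
where $c,c''\in S$ are distinct and infinitely close. Two clusters are
nested or disjoint. We consider only clusters at an appreciable distance
from $\partial\Delta$.

Choose a point $c$ in each cluster $S'$ and surround $S'$ by the annulus
\[
 2\diam S'\le|u-c|\le\rho .
\]
If $S'$ is not maximal, $\rho$ is one third of the distance from $c$ to
$S\setminus S'$. If $S'$ is maximal, $\rho$ is any sufficiently small
appreciable number. If $S'=\{c\}$, the annulus is a punctured disc.

\begin{Def}
A \emph{neck} is a strip $t_-\le\Re\zeta\le t_+$ together with a function
$h$ on it, of one of the following two kinds.
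\begin{enumerate}
\item $\zeta=u$ and $h\in\PP_J$. Here $J$ has infinite length, and
$[t_-,t_+]$ is $J$ shortened by $1$ at each end.
\item $\zeta=\log(u-c)$ covers the annulus of a cluster, and $h$ is a
branch of $V$.
\end{enumerate}
\end{Def}

From now on $t$ denotes $\Re\zeta$. The length $L=t_+-t_-$ is infinite. We
allow $t_-=-\infty$ or $t_+=+\infty$, and call such an end \emph{open}.

In both cases $h$ satisfies an equation \eqref{eq:diff} in the variable
$\zeta$. In the second case it is given by the characteristic polynomial
of the monodromy of $V$. Put
\[
 M(t)=\max_{0\le y\le H}|h(t+iy)| .
\]
By \eqref{eq:diff} we have $|h(t+iy)|\le CM(t)$ for $y$ in any finite
range, with $C$ independent of $t$.

\subsection{The spectrum of a neck is almost real}
Put $\ell=2\pi/q$ for a neck of the first kind, and $\ell=2\pi$ for a neck
of the second kind. Let $\mathsf M$ be the shift $\zeta\mapsto\zeta+i\ell$.

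\begin{Lem}\label{lem:spectrum}
There is a nonzero internal polynomial $Q$ such that $Q(\mathsf M)h=0$ and
all roots $\mu$ of $Q$ satisfy $|\log|\mu||\le\pi\ell/(2L)$.
\end{Lem}

\begin{proof}
The whole argument is internal, and dimensions may be infinite integers.
If an end is open, apply it to arbitrarily long substrips.

Project the cycles to the algebraic curves $\{e^{qU}=e^{qu}\}\subset X$.
Outside a discrete subset of the strip these curves, with their smooth
compactifications, form a smooth family. The cycle and its shifts span a
real space of single-valued flat sections of homology, on which $\mathsf M$
acts. Let $Q$ be its characteristic polynomial. On combinations of loops
around punctures the eigenvalues are roots of unity. It remains to consider
the homology of the compact curves.

Let $\gamma\ne0$ be one of our real sections in this homology, and let
$\|\gamma\|$ be its Hodge norm. Complete $\gamma$ locally to a real
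symplectic basis as its first vector, and let $Z(\zeta)$ be the period
matrix. Then
\[
 \|\gamma\|^{-2}=1/\bigl((\Im Z)^{-1}\bigr)_{11}
 =\min\{x^{\mathsf T}(\Im Z)\,x:\ x\text{ real},\ x_1=1\}.
\]
This is a minimum of harmonic functions. So $\|\gamma\|^{-2}$ is positive
and superharmonic, and it extends across the discrete set.

Comparison with the Green function of the strip gives
$\|\gamma\|^{-2}\ge c\,e^{-\pi|\Im\zeta|/L}$ along each vertical line, for
some $c>0$. Hence at a fixed point
$\|\mathsf M^k\gamma\|=O(e^{\pi|k|\ell/2L})$ as $k\to\pm\infty$. This
bounds the eigenvalues.
\end{proof}

\subsection{Approximation by exponential polynomials}
Let $\chi(s)=\sum a_je^{iy_js}$ be the symbol of \eqref{eq:diff}. One of
the two extreme terms dominates when $|\Im s|$ is large. So there is a
finite $\beta$ such that
\begin{equation}\label{eq:chi}
 |\chi(s)|\ge C^{-1}\max(1,e^{-H\Im s})
\end{equation}
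for $|\Im s|\ge\beta$. Also, $\chi$ has a finite bound on each horizontal
strip $|\Im s|\le C$.

Two facts follow from the Jensen and Cartan inequalities. First, $\chi$ has
finitely many zeros in each vertical strip of finite width. Second, there
is a set $\mathscr B$ that meets every interval of length $1$, such that
\eqref{eq:chi} holds with one finite $C$ on all lines
$\Re s=b\in\mathscr B$. The numbers $b$ may be infinite.

\begin{Lem}\label{lem:mellin}
Let $b_1\le b_2$ belong to $\mathscr B$. There is an exponential polynomial
$h_0$ such that
\begin{equation}\label{eq:dichotomy}
 |h-h_0|(t+iy)\le
 C\bigl(M(t_1)e^{b_1(t-t_1)}+M(t_2)e^{-b_2(t_2-t)}\bigr)
\end{equation}
whenever $[t_1,t_2]\subseteq[t_-,t_+]$, $t_1+1\le t\le t_2-1$ and
$|y|\le H+5$. The constant does not depend on $b_1,b_2,t_1,t_2$.

The exponents of $h_0$, counted with multiplicities, are among the zeros
of $\chi$ in $b_1<\Re s<b_2$, and they satisfy $|\Im s|\le\pi/(2L)$.
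\end{Lem}

\begin{proof}
Put
\[
 E_a(s)=\sum_ja_je^{iy_js}\int_a^{a+iy_j}h(\xi)e^{-s\xi}\,d\xi .
\]
By \eqref{eq:diff} and Cauchy's theorem,
\begin{equation}\label{eq:leontev}
 \chi(s)\int_{a}^{a'}h(\xi)e^{-s\xi}\,d\xi=E_a(s)-E_{a'}(s)
\end{equation}
for any points $a,a'$ of the strip. Wherever \eqref{eq:chi} holds, we have
\[
 |E_{t_i}(s)/\chi(s)|\le C\,M(t_i)\,e^{-t_i\Re s}/(1+|\Im s|).
\]

For real $\zeta\in(t_1,t_2)$ the inversion formula gives
\[
 h(\zeta)=\frac1{2\pi i}\int_{\Re s=b_1}
 \frac{E_{t_1}(s)-E_{t_2}(s)}{\chi(s)}\,e^{s\zeta}\,ds .
\]
In the term with $E_{t_1}$, deform the contour to the boundary of the
half-strip $\{\Re s\le b_1,\ |\Im s|\le\beta\}$. In the term with
$E_{t_2}$, deform it to the boundary of
$\{\Re s\ge b_2,\ |\Im s|\le\beta\}$. Jordan's lemma justifies both
deformations.

We collect the sum $h_0$ of the residues of
$E_{t_2}(s)e^{s\zeta}/\chi(s)$ in $b_1<\Re s<b_2$. The two new integrals
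converge for all complex $\zeta$ with $t_1<\Re\zeta<t_2$, and estimating
them gives \eqref{eq:dichotomy}.

By \eqref{eq:leontev} the residues of $E_ae^{s\zeta}/\chi$ do not depend
on the complex point $a$. Hence $h_0$ does not depend on $t_1,t_2$, and
the linear map $h\mapsto h_0$ commutes with vertical shifts. Therefore
$Q(\mathsf M)h_0=0$, and Lemma~\ref{lem:spectrum} gives the bound on
$\Im s$.
\end{proof}

\begin{Cor}\label{cor:runaway}
Let $t'-t_1\ge1$ be finite, and let $M(t')/M(t_1)$ be infinite. Then there
is an infinite $b>0$ such that
\[
 M(t)\le C\,M(t_2)\,e^{-b(t_2-t)},\qquad t_1+1\le t\le t_2-1,
\]
for every $t_2\ge t'+1$ in the neck. In particular, the end $t_+$ is not
open. The symmetric statement holds for growth towards $t_-$.
\end{Cor}

\begin{proof}
Choose an infinite positive $b\in\mathscr B$ such that
$e^{b(t'-t_1)}M(t_1)/M(t')$ is infinitesimal. Apply \eqref{eq:dichotomy}
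with $b_1=b_2=b$, so that $h_0=0$. At $t=t'$ the second term must be the
larger one. The ratio of the two terms does not depend on $t$, which gives
the inequality. If $t_+=+\infty$, letting $t_2\to+\infty$ contradicts
Lemma~\ref{lem:growth}.
\end{proof}

\begin{Cor}\label{cor:count}
Let $h\not\equiv0$, and suppose that $M(t')/M(t)$ is finite whenever
$1\le|t-t'|\le2$. Then $h$ has finitely many zeros in
$\{t_-+1\le\Re\zeta\le t_+-1,\ |\Im\zeta|\le\pi\}$.
\end{Cor}

\begin{proof}
The ratios form an internal set. So there is a finite $b_0$ with
\begin{equation}\label{eq:lip}
 |\log M(t)-\log M(t')|\le b_0(|t-t'|+1).
\end{equation}
Choose finite $b_1<-b_0-1$ and $b_2>b_0+1$ in $\mathscr B$, and fix any
$[t_1,t_2]\subseteq[t_-,t_+]$. Then \eqref{eq:dichotomy} gives
\[
 |h-h_0|(t+iy)\le C\,M(t)\,e^{-\min(t-t_1,\,t_2-t)} .
\]

By \eqref{eq:lip} and Jensen's inequality, $h$ has at most $C$ zeros in
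each rectangle $[t,t+1]+i[-\pi,\pi]$. By Cartan's inequality this rectangle
is surrounded, within distance $1$, by a contour on which $|h|\ge M(t)/C$.
Rouch\'e's theorem applies to these contours, except within a finite
distance of $t_1$ and $t_2$. It therefore suffices to bound the number of
zeros of $h_0$ in $[t_1,t_2]+i[-5,5]$, independently of $t_1$ and $t_2$.

Recall the classical bound of de la Vall\'ee Poussin and P\'olya. A nonzero
real exponential polynomial of order $N$ whose exponents satisfy
$|\Im s|\le\sigma$ has fewer than $N$ zeros on any interval shorter than
$\pi/\sigma$. The order of $h_0$ is finite. Apply the bound to $\Re h_0$ on
the horizontal sides with $\sigma=\pi/(2L)$, and on the vertical sides with
$\sigma=\max|b_i|$. The variation of $\arg h_0$ along the boundary is then
at most $C$, and the argument principle completes the proof.
\end{proof}

\section{Noetherian induction and proof of Theorems~\ref{thm:main}
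and~\ref{thm:center}}

\subsection{Sites and sizes}
The thick parts of the $u$-plane will be called \emph{sites}. A site is
the finite part of the plane in a certain affine chart, together with a
class of germs.
\begin{itemize}
\item An \emph{outer site} has the chart $u-a$, where $a$ is a wall. Its
germs are the tame germs. Walls at a finite distance from each other define
the same site.
\item An \emph{inner site of $V$} has the chart $(u-c)/\diam S'$, where
$S'\ni c$ is a cluster with at least two points. Its germs are the branches
of $V$.
\end{itemize}
There are finitely many outer sites, and finitely many inner sites for
each $V$. Every end of a neck that is not open lies in a site, and there
the function of the neck is a germ of that site. This follows from
Lemmas~\ref{lem:disc} and~\ref{lem:strip}.

Distances at a site are measured in its chart. A polygonal path of finite
length is \emph{regular} for $h$ if $h$ continues along it with radii of
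convergence that are not infinitesimal. Such a path is \emph{generic} if it
consists of horizontal and vertical segments lying on lines that are not
infinitely close to a point of $\CC$ or, in the vertical case, to a wall.

Generic paths are regular for all germs of the site. Since $\CC$ is
countable, saturation provides suitable lines in every strip of appreciable
width. So every regular path can be approximated by generic ones, and its
endpoint can be surrounded by a small generic square. We always start
continuation from a point on such lines.

A \emph{size} is a nonempty set of nonnegative numbers that contains, with
$\sigma$, every number in $[0,C\sigma]$ for every finite $C$. Sizes are
totally ordered by inclusion.

\begin{Def}
For a germ $h$ at a site, let $\Gamma(h)$ be the size generated by the
values of $|h|$ at the ends of regular paths. The germ is \emph{good} if
$\Gamma(h)$ is generated by one number, and \emph{bad} otherwise.
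\end{Def}

Continuation along a regular path does not change $\Gamma(h)$. At an outer
site, neither does translation by $2\pi i\,\kappa\cdot k$. By the maximum
principle on small squares, generic paths suffice to generate $\Gamma(h)$.
Consequently
\begin{equation}\label{eq:sum}
 \Gamma(h_1+h_2)\subseteq\Gamma(h_1)\cup\Gamma(h_2).
\end{equation}

\begin{Lem}\label{lem:good}
Let $h\ne0$ be good, with $\Gamma(h)$ generated by $\sigma$. Let $E$ be a
disc, segment or circular arc of appreciable diameter, reached by a regular
path. Suppose that $h$ is holomorphic within an appreciable distance of
$E$. Then $\max_E|h|/\sigma$ is appreciable.
\end{Lem}

\begin{proof}
The upper bound is the definition of $\Gamma(h)$. Join $E$ to a point
where $|h|\ge\sigma/C$ by a finite chain of discs of appreciable radii on
which $|h|\le C\sigma$. The two-constants theorem gives
$\sigma\le C(\max_E|h|)^\alpha\sigma^{1-\alpha}$ with an appreciable
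$\alpha>0$.
\end{proof}

\subsection{A bad germ produces a larger one}

\begin{Lem}\label{lem:exit}
Let $h$ be a germ at a site. There are a number $\sigma_0$ and finitely
many necks, each with an end $t_*$ at this site, such that $\Gamma(h)$ is
generated by $\sigma_0$ and the numbers $M(t)$ of these necks with $t-t_*$
finite. At an inner site of $V$ the necks belong to the same $V$.
\end{Lem}

\begin{proof}
At an inner site, choose finitely many continuations of $h$ along regular
loops that span all such continuations. Take the necks given by these
functions on the annuli adjacent to the site. Slit the region between these
annuli so that it becomes simply connected, and let $\sigma_0$ be the
supremum of the chosen functions there. Every continuation of $h$ is a
$\Q$-linear combination of them, so the claim follows.

At an outer site, consider the intervals $J$ that meet the site and whose
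length is not infinitesimal. Consecutive ones are separated by a group of
infinitely close walls, and the two extreme ones have infinite length. Let
$N_J\subseteq\PP_J$ be the submodule generated by the continuations of $h$
along generic paths ending over $J$. Since $R$ is Noetherian, finitely many
of these continuations generate $N_J$. Fix one such generator $h_1$.

Let $\Pi$ be the rectangle $0\le\Im u\le H$ over $J$, modified as follows.
It is extended by a small appreciable $\e$ beyond each adjacent group of
walls of the site. If $J$ is extreme, it is cut off at the end of the neck
over $J$.

Continue $h_1$ horizontally in $\Pi$. Lemma~\ref{lem:disc}, applied in
finitely many discs, shows that its possible singularities form a finite
set on the walls. For each of the maximal clusters take the neck of $h_1$
with $\rho=4\e$. If $J$ is extreme, take also the neck of $h_1$ over $J$.

Let $\sigma_1$ be the supremum of $|h_1|$ over the points of $\Pi$ that
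are reached by horizontal segments staying at distance at least $\e$ from
the singularities. Then $\sigma_1\in\Gamma(h)$. Any other point of $\Pi$
lies within $4\e$ of a cluster. If it is reached by a horizontal segment
that is not infinitely close to a singularity, then at this point
$|h_1|\le CM(t)$ for the corresponding neck, with $t-t_*$ finite.

Do this for all generators and all $J$. Let $\sigma_0$ be the largest
$\sigma_1$, and let $\Gamma'$ be the size generated by $\sigma_0$ and the
numbers $M(t)$ with $t-t_*$ finite. Clearly $\Gamma'\subseteq\Gamma(h)$.

Equation \eqref{eq:diff} expresses $h_1$ at any finite height as a finite
combination of its values at heights in $[0,H]$. It persists under
continuation along generic horizontal lines, because the shifts preserve
$\CC$. So $|h_1|$ takes values in $\Gamma'$ on all generic segments over
$J$, and on the horizontal ones that cross an adjacent group of walls by at
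most $\e$. The same is then true for every element of $N_J$. Every generic
path is a concatenation of such segments. Hence
$\Gamma(h)\subseteq\Gamma'$.
\end{proof}

\begin{Prop}\label{prop:good}
All germs at all sites are good.
\end{Prop}

\begin{proof}
Let $h$ be bad. Sizes are totally ordered, so one of the necks of
Lemma~\ref{lem:exit} generates $\Gamma(h)$ by itself. Say $t_*=t_-$. Since
$\Gamma(h)$ is not generated by one number, there is a finite
$t'-t_-\ge1$ for which $M(t')/M(t_-)$ is infinite.

By Corollary~\ref{cor:runaway}, the other end $t_+$ lies in a site, and
$M(t_+)/M(t)$ is infinite for $t_-+1\le t\le t_+-1$. Let $h'$ be the germ
defined by the neck at that site. Taking $t=t_+-1$, we see from
Lemma~\ref{lem:good} that $h'$ is bad. Taking $t-t_-$ finite, we see that
$M(t_+)\notin\Gamma(h)$, and so $\Gamma(h)\subsetneq\Gamma(h')$.

Iterating, we obtain bad germs $h^{(1)},h^{(2)},\dots$ with strictly
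increasing sizes.

Suppose that some outer site occurs infinitely often. Continue the germs
that occur there to a fixed strip $J$ of this site. By \eqref{eq:sum} and
invariance under translations, the sets
\[
 \{h\in\PP_J:\ \Gamma(h)\subseteq\Gamma(h^{(i)})\}
\]
are $R$-submodules. They form an infinite strictly increasing chain in a
finitely generated module, which is impossible.

Otherwise all sites from some point on are inner, and they belong to one
space $V$. One of them occurs infinitely often. The same construction gives
an infinite strictly increasing chain of subspaces of $V$, which is also
impossible.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
Every neck with $h\not\equiv0$ satisfies the hypothesis of
Corollary~\ref{cor:count}. Near an end this follows from
Proposition~\ref{prop:good} and Lemma~\ref{lem:good}. An infinite ratio
elsewhere would produce one at an end, by Corollary~\ref{cor:runaway}.

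The integral $I$ is tame at every point of $\Omega$. By
Corollary~\ref{cor:count} it has finitely many zeros in the parts of
$\Omega$ that lie in necks of the first kind, at distance at least $1$ from
their ends. The rest of $\Omega$ is covered by finitely many discs of
radius $\eta/2$. Fix one of them, and apply Lemma~\ref{lem:disc} to $I$ in
the concentric disc of radius $\eta$.

Cut the part of $\Omega$ in this disc along the horizontal and vertical
lines through the points of $S$. On each of the resulting convex pieces $I$
is a branch of $V$. By Corollary~\ref{cor:count}, each piece contains
finitely many zeros in the annuli of the clusters, away from their ends. If
a point of $S$ lies in $\Omega$, then the order of $I$ there is finite by
\eqref{eq:lip}.

What remains is covered by finitely many discs, each of which has
appreciable radius in the chart of some site. We may take them so that the
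concentric discs three times larger miss $S$. In each of them the number of
zeros is finite by Proposition~\ref{prop:good}, Lemma~\ref{lem:good} and
Jensen's inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{ssec:proof}
We return to the ordinary universe. Fix $d$ and a rational $\delta>0$. Let
$\mathsf S_N$ be the following sentence: every nonzero pseudoabelian
integral of degree at most $d$ with $\delta_{K(d)}(\l)\ge\delta$ has at
most $N$ zeros.

We claim that $\mathsf T$ proves $\mathsf S_N$ for some $N$. If not, the
compactness theorem gives an $\aleph_1$-saturated model $\MM$ of
$\mathsf T$ containing such an integral with at least $N_*$ zeros, where
$N_*$ is an infinite integer. The matrix $G$ of Section~\ref{ssec:res}
belongs to a finite list computed from $d$, so it is ordinary.
Lemma~\ref{lem:generic}, applied in $\MM$, then contradicts
Proposition~\ref{prop:finite}.

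To compute $\Psi(d,\delta)$, enumerate the proofs in $\mathsf T$ until one
ends with a sentence $\mathsf S_N$, and output $N$. The search stops by the
claim. The output is a valid bound because $\mathsf T$ is sound. \qed

\subsection{Proof of Theorem~\ref{thm:center}}
Fix $n,e\le d$. Make an affine change of variables, rescale the $p_j$, and
replace $\l$ by $-\l$ if necessary. We may then assume that $p_j(0)=1$ and
$\log f=x^2+y^2+\cdots$. The data $(\l,p,\omega_0)$ satisfying these
conditions form a semialgebraic set $\mathscr A$ defined over $\Q$.
Termwise integration gives
\[
 I=\pi\sum_{i\ge1}I_i\,u^i,
\]
where the $I_i$ are computable polynomials in the data with rational
coefficients. Put $Z_j=\mathscr A\cap\{I_1=\dots=I_j=0\}$.

For $j=1,2,\dots$ perform the following steps. Decompose $Z_j$ into
finitely many connected analytic semialgebraic cells, on each of which all
the forms $k\cdot\l$ with $\|k\|\le K(d)$ have constant sign. On each cell
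$\delta_{K(d)}$ is continuous and positive. Find a rational $\delta>0$ such
that $\delta_{K(d)}>\delta$ at some point of every cell. Stop if
$Z_j=Z_{j+\Psi(d,\delta)}$. All these steps are algorithmic \cite{BPR}, and
the procedure stops by the Hilbert basis theorem.

Suppose that it stops at $j$. At each point of $Z_j$ the order of $I$ at
the center exceeds $\Psi(d,\delta)$. By Theorem~\ref{thm:main}, $I\equiv0$
on a nonempty open subset of every cell. So all the polynomials $I_i$
vanish on every cell, and $I\equiv0$ on $Z_j$. We take for $\nu(d)$ the
largest such $j$ over all $n,e\le d$. \qed

\end{document}
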